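\documentclass[12pt,letterpaper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\calc}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\V}{\mathbb V}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
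\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\id}{id}

\title{A Torelli theorem for modular functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The modular functor of a modular fusion category assigns a Hodge structure to every compact Riemann surface. We show that either all mapping class group representations of the modular functor are unitary, or this Hodge structure determines almost every curve of genus $g\ge g_0$, even when it is only given up to isogeny. The bound $g_0$ does not depend on the category.

We also show that a family of curves with general moduli is determined by its quantum monodromy representation, as soon as one Galois conjugate of the modular functor is not unitary. Both results follow from a rigidity theorem for variations of Hodge structure on the moduli space of curves with finite monodromy at the boundary.
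\end{abstract}

\tableofcontents

\section{Introduction}

A topological modular functor attaches vector spaces to oriented surfaces, with actions of mapping class groups and with gluing isomorphisms. A complex-analytic modular functor attaches projectively flat bundles to moduli spaces of curves. The first kind arises from 3d topological field theories, see \cite{Tu} and, without semisimplicity, \cite{HR}. The two kinds are related by the Riemann--Hilbert correspondence \cite{BK}. A flat bundle looks the same at every point, so this correspondence gives no way of reading off a complex structure from a space of conformal blocks.

\medskip

Hodge theory supplies the missing datum. Godfard \cite{Go1,Go2} proved that the conformal blocks of any modular fusion category carry variations of Hodge structure which are compatible with gluing, and which are unique on closed surfaces. For quantum groups in genus zero, geometric constructions are given in \cite{BFM,Go3}. A modular fusion category thus has a period map in each genus, and it is natural to ask how much of a curve this map remembers. The study of these period maps is proposed in \cite{Go1}.

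The closest earlier result concerns the $\mathrm{SO}(3)$ theory of level $5$. Deroin and March\'e \cite{DM} use it to put complex hyperbolic structures on five moduli spaces of dimension at most four. Quantum representations are applied to the complex geometry of compactified moduli spaces also in \cite{EF}. The classical model for our statement is the theorem of Bardelli and Pirola \cite{BP}, that a very general curve of genus at least four is determined by the isogeny class of its Jacobian. In this paper we prove the analogue for all modular fusion categories whose period maps are not all constant.

\subsection*{Statement of the main results}

Let $\calc$ be a modular fusion category over $\C$ and let $V_g$ be its space of conformal blocks in genus $g$. This space has a $\Qb$-form preserved by the mapping class group. A curve $X$ of genus $g$ determines a decomposition $V_g=\bigoplus_pV^p_X$. We write $H_\calc(X)$ for the $\Qb$-form together with this decomposition. An \emph{isogeny} $H_\calc(X)\to H_\calc(Y)$ is any $\Qb$-linear isomorphism respecting the decompositions. It need not respect a polarisation or a lattice.

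We call the modular functor of $\calc$ \emph{bounded} if each of its mapping class group representations preserves a positive definite Hermitian form. In this case all period maps are constant. Our first result says that this is the only obstruction to a Torelli theorem.

\begin{thm}[Theorem~\ref{thm:torelli}]
There is an integer $g_0$ with the following property. Let $\calc$ be a modular fusion category whose modular functor is not bounded, and let $g\ge g_0$. Then for all curves $X$ outside a subset of $\M_g$ of measure zero, and for every curve $Y$ of genus $g$,
\[
 H_\calc(X)\text{ is isogenous to }H_\calc(Y)\quad\Longleftrightarrow\quad X\cong Y .
\]
\end{thm}

The second result does not mention Hodge structures. It also applies to unitary categories such as the Fibonacci category.

\begin{thm}[Theorem~\ref{thm:families}]
Suppose that some Galois conjugate of $\calc$ has a modular functor which is not bounded. Let $X\to B$ and $Y\to B$ be families of smooth curves of genus $g\ge g_0$ over a connected smooth variety, the first of which dominates $\M_g$. If the two representations $\pi_1(B)\to\mathrm{PGL}(V_g)$ are conjugate, then $X_b\cong Y_b$ for all $b\in B$.
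\end{thm}

The main technical result is Theorem~\ref{thm:rigid}. It applies to any variation of Hodge structure on $\M_g$ for which Dehn twists have finite order and the subgroups that push a subsurface around its complement have unbounded image. It states that every local symmetry of such a variation is a mapping class.

Generic Torelli theorems are often proved by degeneration, as in \cite{FS}. There, infinite monodromy makes the boundary of moduli space visible to the period map. In our setting the period map extends across the boundary, and no formula for it is available. We recognise a boundary divisor $\Delta=\Mb_{g_1,1}\times\Mb_{g_2,1}$ with $g_1\approx g_2$ by the fact that the period map splits into two halves along it. That no other divisor splits in this way follows from the nef cone theorem of \cite{GKM} and from quasirandomness of finite quotients of mapping class groups. We then use that the first order neighbourhood of $\Delta$ does not retract onto $\Delta$. The obstruction class singles out the motion of the node along the two components, and from this we recover the components themselves.

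\medskip

The results have three limitations. They concern almost every curve and not every curve. The constant $g_0$ is not made explicit, and it depends through \cite{NP} on the classification of finite simple groups. Finally, we treat the modular functors of \cite{HR} only for semisimple $\calc$, see Remark~\ref{rem:nonss}.

\medskip

The paper has the following structure. Section~\ref{sec:prelim} contains the Hodge-theoretic and group-theoretic tools. In Section~\ref{sec:moduli} we study variations of Hodge structure on the moduli space of curves and near its boundary. Section~\ref{sec:rigid} proves the rigidity theorem, and Section~\ref{sec:mf} applies it to modular functors.

\subsection*{Conventions}

We work over $\C$. We write $\T_g$ for Teichm\"uller space, $\Mod_g$ for the mapping class group of the closed surface of genus $g$, and $\Mod_k^1$ for that of the surface of genus $k$ with one boundary circle. A \emph{base} is a connected smooth proper Deligne--Mumford stack with projective coarse space. Every base is the image of a smooth projective variety under a generically finite morphism, and a morphism to the coarse space lifts to the stack after such a cover. We pass to these covers without comment. A property holds at a \emph{very general} point if it holds outside a countable union of proper subvarieties. Throughout, $g$ exceeds an absolute constant $g_0$.

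\section{Preliminaries}\label{sec:prelim}

In this section we attach a semisimple Lie algebra to a variation of Hodge structure and record the ranks of its simple factors. We then prove a combinatorial lemma about such rank functions. For background we refer to \cite{De,Gr,Si}.

\subsection{Variations and their Lie algebras}

By a \emph{variation} we mean a polarisable complex variation of Hodge structure $\V=\bigoplus_p\V^p$. The flat connection has components of degrees $-1,0,1$. The component of degree $-1$ is the Higgs field $\theta$, and that of degree $1$ is its adjoint $\bar\theta$. The Higgs field is the derivative of the period map.

We use the following standard facts about a variation on a base. Its monodromy is semisimple. The homogeneous components of a flat section are flat. The grading on an irreducible local system is unique up to a shift. In particular, $\theta=0$ if and only if the monodromy is bounded.

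The \emph{Griffiths class} $\eta=\sum_p p\,c_1(\V^p)$ is represented by a semi-positive form with the same kernel as $\theta$. So $\eta$ is nef, and if $\eta^d\ne0$ then $\theta$ has generic rank at least $d$. We call an irreducible curve \emph{null} if $\theta$ vanishes along it, or equivalently if $\eta$ has degree zero on it.

\begin{definition}
Let $\V$ be a variation on a base $S$. Trivialise it by flat sections over a small ball, and let $\fg_S$ be the Lie algebra generated by all values of $\theta$ and $\bar\theta$ on the ball.
\end{definition}

By real analyticity the ball may be replaced by the universal cover. Hence $\fg_S$ is a sub-local system of $\End\V$. For a morphism $u\colon S'\to S$ we have $\fg_{S'}\subset u^*\fg_S$, with equality if $u$ is dominant.

\begin{lemma}\label{lem:lie}
Let $\fh$ be the Lie algebra of the Zariski closure of the monodromy of $\V$.
\begin{enumerate}
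\item $\fg_S$ is the sum of those simple ideals $Q\subset\fh$ for which the component $\theta_Q$ is non-zero. These are the simple ideals with unbounded monodromy.
\item Let $\V'$ be a second variation on $S$. Any flat isomorphism of Lie algebras $\fg_S\to\fg'_S$ preserves the gradings and carries $\theta$ to $\theta'$.
\item If $S=S_1\times S_2$, then $\fg_S=\fg_{S_1}\oplus\fg_{S_2}$. The summand $\fg_{S_i}$ is pulled back from $S_i$ and receives the Higgs field in the directions of $S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The reductive Lie algebra $\fh$ is the annihilator of all flat tensors. These are sums of homogeneous flat tensors, which are killed by $\theta$ and $\bar\theta$. So $\fh$ is graded and contains the values of $\theta$ and $\bar\theta$. Its centre consists of semisimple elements and thus lies in degree $0$. Therefore $\fg_S\subset[\fh,\fh]$, and $\fg_S$ is an ideal because it is stable under monodromy. On a finite cover each simple ideal $Q$ is a variation with Higgs field $\mathrm{ad}\,\theta_Q$. The claims follow.

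(2) On a finite cover each simple ideal is an irreducible local system. Its grading is therefore unique up to a shift, and the Killing form shows that the degrees are symmetric about $0$. So the isomorphism is graded. It then intertwines $\mathrm{ad}\,\theta$ with $\mathrm{ad}\,\theta'$.

(3) We have $\fh=\fh_1+\fh_2$ with commuting summands. By (1), applied to the slices, the Higgs field along $S_i$ takes values in $[\fh_i,\fh_i]$. The ideal $[\fh_1,\fh_1]$ has trivial monodromy and zero Higgs field along $S_2$, so it is pulled back from $S_1$. The same holds with the indices exchanged.
\end{proof}

We call the simple ideals of a fibre of $\fg_S$ the \emph{factors} of $S$. For a set $A$ of factors let $\rk A$ be the generic rank of $\theta_A=(\theta_Q)_{Q\in A}$ on the universal cover. It is the dimension of the sum of the non-zero subspaces $(\ker\theta_Q)^\perp$, $Q\in A$, of a general cotangent space. So $\rk$ is monotone, submodular and invariant under $\pi_1(S)$.

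\begin{lemma}\label{lem:restrict}
\begin{enumerate}
\item Let $S'\to S$ be a morphism of bases, and let the set of factors of $S$ be $A_1\sqcup A_2$. Then the set of factors of $S'$ is a union $B_1\cup B_2$ with $\rk B_i\le\rk A_i$.
\item Let $S'\to S_1\times S_2$ be a morphism which dominates $S_2$. Then the factors of $S_2$ form a subset of the factors of $S'$, with the same ranks.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $B_i$ consist of the factors of $S'$ that are not killed by the projection $\fg_S\to\bigoplus_{Q\in A_i}Q$. This projection is injective on their sum, so $\theta_{B_i}$ has the same kernel as the pullback of $\theta_{A_i}$. For (2), the projection $\fg_{S'}\to\fg_{S_2}$ is surjective and respects Higgs fields.
\end{proof}

\subsection{Rank functions with quasirandom symmetry}

Let $k\ge3$. By \cite{BGP}, every proper subgroup of $\Mod_k$ or $\Mod_k^1$ has index at least
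\begin{equation}\label{eq:index}
 2^{k-1}(2^k-1).
\end{equation}
By \cite{NP}, a finite group whose smallest non-trivial representation has dimension $d>1$ has a proper subgroup of index at most $cd^2$, where $c$ is absolute. Since $\Mod_k^1$ is perfect, there is an absolute $c'>0$ such that
\begin{equation}\label{eq:quasi}
 \dim\pi\ge c'\,2^k
\end{equation}
for every non-trivial irreducible representation $\pi$ of a finite quotient of $\Mod^1_k$. We use this through the next lemma, whose mixing estimate is that of Gowers \cite{Gow}.

\begin{lemma}\label{lem:quasi}
Let a finite group $\Gamma$ act transitively on a set $\Omega$. Let $\rk$ be an invariant, monotone, submodular, integer valued function on subsets of $\Omega$, with $\rk\varnothing=0$ and $R=\rk\Omega\ge77$. Suppose that all non-trivial irreducible representations of $\Gamma$ have dimension at least $R^6$. Then there is no covering $\Omega=B_1\cup B_2$ with
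\[
 \rk B_1+\rk B_2\le R+8,\qquad \rk B_1,\ \rk B_2\le \tfrac23R .
\]
\end{lemma}

\begin{proof}
Suppose there is one. We may take $B_1$ and $B_2$ disjoint. Let $\mu$ be the uniform probability measure on $\Omega$. For a sequence $Q_1,\dots,Q_m$ of total rank $R$, put
\[
 w_j=\rk\{Q_1,\dots,Q_j\}-\rk\{Q_1,\dots,Q_{j-1}\}.
\]
Submodularity and invariance give
\begin{equation}\label{eq:greedy}
 \sum_{j\,:\,\gamma Q_j\in A}w_j\le\rk A\qquad(\gamma\in\Gamma,\ A\subset\Omega).
\end{equation}
Averaging over $\gamma$ yields $R\,\mu(A)\le\rk A$. It follows that $\beta=\mu(B_1)$ lies in $[\frac13,\frac23]$. It also follows that, for any set of rank less than $R$, the elements which increase its rank have measure at least $1/R$.

Let $\phi=1_{B_1}-\beta$ and $\kappa(Q,Q')=\mathbb E_\gamma\,\phi(\gamma Q)\phi(\gamma Q')$. For fixed $Q$, the function $\kappa(Q,-)$ is the image of $\phi$ under convolution with $F(\gamma)=\phi(\gamma Q)$. By Plancherel's formula this operator has norm at most $\|F\|_2/\sqrt{\dim\pi}$ on an irreducible representation $\pi$. Since $\phi$ has mean zero and $\|F\|_2=\|\phi\|_2\le\frac12$, we get $\|\kappa(Q,-)\|_2^2\le1/(16R^6)$. So $|\kappa(Q,Q')|\le R^{-2}$ outside a set of $Q'$ of measure at most $1/(16R^2)$.

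We can therefore choose the sequence step by step, in at most $R$ steps, so that all $w_j\ge1$ and $|\kappa(Q_i,Q_j)|\le R^{-2}$ for $i\ne j$. The random variable $\sum_jw_j1_{B_1}(\gamma Q_j)$ then has variance at least
\[
 \beta(1-\beta)\sum_jw_j^2-1\ \ge\ \tfrac29R-1\ >\ 16 .
\]
By \eqref{eq:greedy} it takes values in $[R-\rk B_2,\ \rk B_1]$. This interval has length at most $8$, so the variance is at most $16$. This is a contradiction.
\end{proof}

\section{Variations on the moduli space of curves}\label{sec:moduli}

In this section we first collect positivity properties of the Griffiths class. We then characterise one boundary divisor in terms of the variation and describe its first order neighbourhood. Finally, we show that the period map has no infinitesimal symmetries.

\subsection{Positivity}

Let $\Mb_g(r)$ be the stack of $r$-twisted stable curves, and let $\Mb_k^1(r)$ be its version with one twisted marked point and a section, see \cite[Sec.~2.1]{Go2}. These are bases. Their fundamental groups are the quotients of $\Mod_g$ and $\Mod_k^1$ by the $r$-th powers of all Dehn twists. Gluing gives morphisms $\Mb_k^1(r)\times\Mb_{g-k}^1(r)\to\Mb_g(r)$.

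For $k\ge3$ the classes $\lambda,\psi_1,\dots,\psi_n$ form a basis of the rational Picard group of $\M_{k,n}$ \cite{AC}. We need the following result.

\begin{theorem}[{\cite[Thms.~0.9 and 2.1]{GKM}}]\label{thm:gkm}
Let $k\ge3$. A non-zero nef class on $\Mb_{k,n}$ is either pulled back from a nef class on $\Mb_{k,n-1}$ along a forgetful map, or it is big and has positive degree on every curve that meets $\M_{k,n}$. A nef class $a\lambda-\sum_ib_i\delta_i$ on $\Mb_k$ satisfies $2b_0\ge b_i$ for $i\ge1$.
\end{theorem}

Since $\M_k$ contains complete curves, a non-zero nef class on $\Mb_k$ has $a>0$. Applying the theorem to Griffiths classes we also see that
\begin{equation}\label{eq:rank}
 \text{a non-zero Higgs field on $\Mb_k(r)$ or $\Mb_k^1(r)$ has generic rank at least $3k-3$.}
\end{equation}

For $1\le i\le g/2$, cut the surface of genus $g$ into pieces of genus $i$ and $g-i$. The \emph{pushing subgroup} $\Pi_i\subset\Mod_g$ is the kernel of $\Mod^1_{g-i}\to\Mod_{g-i}$. It is the monodromy group of the family in which the node moves along a fixed component of genus $g-i$. In the rest of this section and in Section~\ref{sec:rigid} we fix a variation $\V$ on $\Mb_g(r)$ such that
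\begin{equation}\label{eq:P}
 \text{each $\Pi_i$ has unbounded image.}\tag{P}
\end{equation}
We write $\fg$ for its Lie algebra and $\eta=a\lambda-\sum_ib_i\delta_i$ for its Griffiths class.

\begin{lemma}\label{lem:big}
Let $\Mb_{k,n}$, with $k\ge3$, be one of the moduli spaces whose product parametrises a closed stratum of $\Mb_g$. The restriction of $\eta$ to $\Mb_{k,n}$ is big and has positive degree on every curve that meets $\M_{k,n}$.
\end{lemma}

\begin{proof}
The degree of $\eta$ on the family with monodromy $\Pi_i$ is a positive multiple of $b_i$. So \eqref{eq:P} gives $b_i>0$ for $i\ge1$, and then $b_0>0$ and $a>0$. On $\M_{k,n}$ the class $\eta$ restricts to $a\lambda+\sum_jb_{i(j)}\psi_j$, where $i(j)$ is the type of the $j$-th node. All coefficients are non-zero, so this is not a pullback along a forgetful map. Now apply Theorem~\ref{thm:gkm}.
\end{proof}

Put $g_1=\lfloor g/2\rfloor+1$ and $g_2=g-g_1<g_1$. Let $\Delta$ be the boundary divisor of curves with a node of type $(g_1,g_2)$, and let $\delta$ be the corresponding Cartier divisor on the stack $\Mb_g$. Let $\U\subset\Mb_g$ be the open set of curves with a component of geometric genus at least $g_1$. There is only one such component, which we call the \emph{large} one. Stability implies
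\[
 \Delta\cap\U=\M_{g_1,1}\times\Mb_{g_2,1}.
\]
We also put $\Delta^\circ=\M_{g_1,1}\times\M_{g_2,1}$. The set $\U^\circ=\M_g\cup\Delta^\circ$ is open.

\begin{lemma}\label{lem:null}
A null curve $\gamma$ which meets $\U$ lies in $\U$, and the normalisation of the large component is constant along it as a pointed curve. Moreover $\delta\cdot\gamma\le0$. No null curve meets $\U^\circ$.
\end{lemma}

\begin{proof}
Lift $\gamma$ to the product of moduli spaces parametrising the stratum of its generic point. The class $\eta$ is a sum of nef classes pulled back from these spaces. By Lemma~\ref{lem:big}, each component of genus at least $3$ is constant along $\gamma$. So $\gamma$ is either disjoint from $\Delta$ or contained in some $\{y\}\times\Mb_{g_2,1}$. On the latter $\delta=-\psi$, and $\psi$ is nef. If $\gamma$ met $\U^\circ$, all components would be constant.
\end{proof}

\subsection{Recognising a boundary divisor}

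For a morphism $f\colon E\to\Mb_g(r)$ with image $\Delta$ we write $f_s\colon E\dashrightarrow\M_{g_s,1}$, $s=1,2$, for its two components.

\begin{proposition}\label{prop:divisor}
Let $E$ be a smooth projective variety of dimension $3g-4$ with morphisms $f,f'\colon E\to\Mb_g(r)$. Suppose that there is a flat isomorphism of Lie algebras $f^*\fg\cong f'^*\fg$ which identifies the Higgs fields. If $f(E)=\Delta$, then $f'(E)=\Delta$, and $\ker df_s=\ker df'_s$ at a general point for $s=1,2$.
\end{proposition}

\begin{proof}
The two morphisms define the same factors of $E$, with the same ranks. By Lemmas~\ref{lem:lie}(3) and~\ref{lem:big}, the morphism $f$ divides them into two sets $A_1\sqcup A_2$ with
\[
 \rk A_s=3g_s-2,\qquad \ker\theta_{A_s}=\ker df_s\ \text{ at a general point}.
\]
The total rank is $3g-4$. Hence $D=f'(E)$ is a divisor.

Suppose first that $D$ meets $\M_g$ or is one of $\Delta_0,\dots,\Delta_3$. We claim that the preimage of $D$ in $\Mb_{3,1}\times\Mb_{g-3,1}$ dominates $\Mb_{g-3,1}$. This is clear for the four boundary divisors. If $D$ meets $\M_g$, the coefficient of $\lambda$ in its class is non-zero, since all regular functions on $\M_g$ are constant. So the class of $D$ is non-zero on each slice $\M_{3,1}\times\{y\}$, and $D$ meets that slice. This proves the claim.

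We can thus find a base $S'$ with compatible morphisms to $E$ and to $\Mb_3^1(r)\times\Mb_{g-3}^1(r)$ which dominates $\Mb_{g-3}^1(r)$. Let $\Omega$ be one $\Mod^1_{g-3}$-orbit of factors of $\Mb_{g-3}^1(r)$. Their sum is a variation on that base, so $R=\rk\Omega$ satisfies $3g-12\le R\le 3g-11$ by \eqref{eq:rank}. Lemma~\ref{lem:restrict} gives $\Omega=B_1\cup B_2$ with $\rk B_s\le3g_s-2$. Therefore
\[
 \rk B_1+\rk B_2\le R+8,\qquad\rk B_s\le\tfrac32g+1\le\tfrac23R .
\]
For large $g$ this contradicts Lemma~\ref{lem:quasi} and \eqref{eq:quasi}.

So $D=\Delta_j$ with $4\le j\le g/2$. Then $f'$ gives a second division $A_1'\sqcup A_2'$, with ranks $3(g-j)-2$ and $3j-2$. Call a set $A$ of factors a \emph{separator} if $\rk A+\rk A^c=3g-4$. By submodularity the separators form a Boolean algebra, on which $\rk$ is additive. All four sets $A_s$, $A'_s$ are separators.

We show that they are atoms. Consider one of them, belonging to a component of genus $k\ge4$. It contains at most $3k-2$ atoms, and these are permuted by $\Mod_k^1$. By \eqref{eq:index} each is invariant. By \eqref{eq:rank} each then has rank at least $3k-3$, so there is only one. It follows that $\{A_1,A_2\}=\{A_1',A_2'\}$. Comparing ranks gives $j=g_2$ and $A_s=A_s'$.
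\end{proof}

\subsection{The first order neighbourhood}

Let $I$ be the ideal of $\Delta$ in the untwisted stack $\U$. A function $u$ on an open part of $\Delta$ \emph{extends to first order} if it lifts to a section of $\cO/I^2$. The obstruction is a class in $H^1(I/I^2)$.

Let $X_1,X_2$ be curves of genus $g_1,g_2$ without automorphisms, and let $y=(X_1,x)$ be a point of $\M_{g_1,1}$. On the compact curve $\{y\}\times X_2\subset\Delta^\circ$ the conormal bundle is $T_x^*X_1\otimes K_{X_2}$. Integration identifies its $H^1$ with $T_x^*X_1$. For a holomorphic function $u$ near $y$ on $\M_{g_1,1}$, regarded as a function on $\Delta$, we write $\ob(u)\in T_x^*X_1$ for the restriction of the obstruction to this curve.

The next lemma is the first order part of the change of coordinates in the plumbing construction. For a treatment to all orders see \cite{Po}.

\begin{lemma}\label{lem:plumb}
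\begin{enumerate}
\item If $u$ is pulled back from $\M_{g_1}$, then it extends to first order on a neighbourhood of $\{y\}\times\Mb_{g_2,1}$.
\item For any $u$ we have $\ob(u)=c\,du|_{T_xX_1}$, where $c\ne0$ depends only on $g_2$.
\end{enumerate}
Within $\Delta^\circ$ the same statements hold with the two sides exchanged.
\end{lemma}

\begin{proof}
Fix a coordinate $z_1$ at the marked point of the first curve, depending holomorphically on moduli near $y$. Locally on $\Mb_{g_2,1}$ choose such a coordinate $z_2$ for the second curve. Plumbing by $z_1z_2=t$ gives a chart of $\Mb_g$, and hence a local extension of $u$ which is independent of $t$. Rescaling $z_2$ only rescales $t$.

Now replace $z_2$ by $z_2'=z_2+\epsilon z_2^2+\cdots$. The families $\{wz_2=t\}$ and $\{w'z_2'=t\}$ are identified by $w'=wz_2/z_2'$. The two plumbed curves are obtained from this one family by attaching the complement of a disc in the first curve, along $z_1=w$ and along $z_1=w'$ respectively. On the annulus where it is attached we have $z_2=t/w$, so that
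\[
 w'=w-\epsilon t+O(t^2).
\]
Modulo $t^2$, the change of $z_2$ therefore has the same effect as moving the marked point of the first curve by $-\epsilon t$. The two extensions of $u$ differ by $\pm\epsilon t\,\partial u/\partial z_1$ modulo $t^2$, the derivative being taken along the fibre of $\M_{g_1,1}\to\M_{g_1}$. This proves (1).

Along $\{y\}\times X_2$ take for $z_2$ the translates of the charts of an atlas of $X_2$. For a transition function $\tau$ we get $\epsilon=\tau''/2\tau'$. Up to a non-zero constant this cocycle is the Atiyah class of $K_{X_2}$, whose integral is a non-zero multiple of $2g_2-2$. This proves (2).
\end{proof}

\subsection{Jets of the period map}

Call two points of $\M_g$ without automorphisms \emph{equivalent} if there is a biholomorphism between neighbourhoods of them, taking one to the other, which is covered by a flat isomorphism of $\fg$ preserving brackets and Hodge filtrations. We control this relation by jets of the period map, which are algebraic, compare \cite{Ur}.

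\begin{proposition}\label{prop:jets}
There are a dense Zariski open set $M\subset\M_g$ and a constructible set $\mathcal R\subset M\times M$, with finite fibres over $M$, which contains all equivalent pairs of points of $M$.
\end{proposition}

\begin{proof}
By \eqref{eq:rank} we may choose $M$ so that $\theta$ is injective on it and its curves have no automorphisms. Let $\fg_0$ be a fibre of $\fg$, and let $\check D$ be the $\Aut(\fg_0)$-orbit of the Hodge filtration. Let $P\to M$ be the torsor of isomorphisms $\fg_x\to\fg_0$. A point of $P$ defines a germ of an immersion of $M$ into $\check D$. Taking the $k$-jet of its image gives an equivariant map $j^k$ from $P$ to the variety of $k$-jets of submanifolds of $\check D$. The connection and the filtration are algebraic by GAGA, so $j^k$ is algebraic.

Let $\fs\subset\fg_0$ consist of those elements whose vector field on $\check D$ is tangent to the image germ. Suppose that $\fs=0$. A vector in the kernel of $dj^k$ has a vertical part in $\fg_0$ whose vector field is tangent to the germ to order $k$. For large $k$ this part is zero, and then so is the horizontal part. After shrinking $M$, the map $j^k$ is thus an immersion and has finite fibres. We let $\mathcal R$ be the image in $M\times M$ of the set of pairs with equal $k$-jets.

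It remains to exclude $\fs\ne0$. By analytic continuation $\fs$ is stable under $\Mod_g$, so it is a sum of factors. The space $\fs/F^0\fs$ lies in the image of $\theta$. Hence $\fs$ has only the degrees $-1,0,1$, and $\dim\fs^{-1}\le3g-3$. In particular $\fs$ has at most $3g-3$ factors. By \eqref{eq:index} each factor $Q$ is a variation on $\Mb_g(r)$.

The Griffiths class of $Q$ has positive $\lambda$-coefficient. So $\theta_Q$ is non-zero on the moduli space of a tail of genus $3$. Attach $m=\lfloor g/3\rfloor$ such tails to a fixed curve. By Lemma~\ref{lem:lie}(3), the real form of $Q$ defined by the polarisation contains $m$ commuting non-compact semisimple subalgebras. It therefore has real rank at least $m$. Its symmetric space is irreducible and Hermitian, of dimension $\dim Q^{-1}$. By the classification of such spaces \cite{He}, this dimension is at least $m(m+1)/2$. For large $g$ this exceeds $3g-3$.
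\end{proof}

\section{Rigidity of the period map}\label{sec:rigid}

In this section we show that the identity is the only algebraic correspondence of $\M_g$ which preserves $\fg$. We first organise all such correspondences into a finite field extension. We then compute its degree at the divisor $\Delta$, and deduce the rigidity theorem.

\subsection{The field of invariants}

Let $K$ be the function field of $\M_g$ and $\bar K$ an algebraic closure. Consider a $\C$-embedding $\sigma\colon K\to\bar K$. On a smooth projective variety $Z$ whose function field is a large enough finite extension of $K$ in $\bar K$, the inclusion and $\sigma$ define generically finite morphisms $f,f_\sigma\colon Z\to\Mb_g(r)$. We call $\sigma$ \emph{admissible} if $f^*\fg\cong f_\sigma^*\fg$ as local systems of Lie algebras on some such $Z$. By Lemma~\ref{lem:lie}(2) the isomorphism respects gradings and Higgs fields.

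The set $\cS$ of admissible embeddings is finite by Proposition~\ref{prop:jets}. The $\C$-automorphisms of $\bar K$ with admissible restriction to $K$ form a group, which contains $\mathrm{Gal}(\bar K/K)$ with index $|\cS|$. Let $K'\subset K$ be its fixed field. Then $[K:K']=|\cS|$, and $\cS$ is the set of all $K'$-embeddings of $K$. We fix one $Z$ which works for all $\sigma\in\cS$. Let $Z\to N\to\Mb_g$ be the Stein factorisation of $f$ on coarse spaces.

\begin{lemma}\label{lem:mult}
Let $\sigma\in\cS$ and $f'=f_\sigma$.
\begin{enumerate}
\item The valuation $v$ of $K$ defined by $\Delta$ is the only extension of $v|_{K'}$ to $K$. A prime divisor $E\subset Z$ with $f(E)=\Delta$ has the same multiplicity in $f^*\delta$ and in $f'^*\delta$.
\item On $f'^{-1}(\U)$ we have $f'^*\delta\ge f^*\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w$ be the valuation of $E$. The extensions of $w|_{K'}$ to $K$ are the $w\circ\sigma$ with $\sigma\in\cS$. By Proposition~\ref{prop:divisor} they are all multiples of $v$. They agree on $K'$, so they are equal.

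(2) A curve contracted by $f$ is mapped by $f'$ to a point or to a null curve. By Lemma~\ref{lem:null}, the set $f'^{-1}(\U)$ is therefore the preimage of an open subset of $N$. On it the divisor $f'^*\delta-f^*\delta$ has non-positive degree on all contracted curves. Its push-forward to $N$ is effective by (1). The negativity lemma \cite[Lem.~3.39]{KM} shows that it is effective.
\end{proof}

The roles of $f$ and $f'$ may be exchanged in all of this, since the inverse of an automorphism in the above group again belongs to the group.

\begin{proposition}\label{prop:main}
The inclusion is the only admissible embedding.
\end{proposition}

We prove this in three steps. Fix $f'=f_\sigma$. By Proposition~\ref{prop:divisor}, the divisors $E\subset Z$ with $f(E)=\Delta$ define a generically finite correspondence of $\M_{g_s,1}$ with itself, for $s=1,2$. Near a very general point it consists of finitely many local biholomorphisms with pairwise distinct values. We call these its \emph{branches}.

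\subsubsection*{Proof of Proposition~\ref{prop:main}: the branches preserve the fibres}

We show that the branches map fibres of $\M_{g_s,1}\to\M_{g_s}$ to fibres. Begin with $s=1$. Take $y=(X_1,x)$ and $X_2$ very general, and put $C=\{y\}\times X_2$. The coarse moduli space is smooth near $C$.

Let $\Lambda$ be a connected component of $f^{-1}(C)$. Choose a small neighbourhood $W$ of $C$ and the component $U$ of $f^{-1}(W)$ which contains $\Lambda$. Then $f\colon U\to W$ is proper and generically finite, of some degree $m\ge1$, and $U\cap f^{-1}(C)=\Lambda$.

An irreducible component of $\Lambda$ which dominates $C$ passes through a general point of one of the divisors $E$. By Proposition~\ref{prop:divisor}, $f'$ maps it into $\{y'\}\times\Mb_{g_2,1}$ for a general point $y'\in\M_{g_1,1}$. The other components are contracted by $f$. Lemma~\ref{lem:null} and connectedness now give
\begin{equation}\label{eq:slice}
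 f'(\Lambda)\subset\{y'\}\times\Mb_{g_2,1}
\end{equation}
for a single $y'$. Let $\alpha$ be the branch with $\alpha(y)=y'$. Every branch at $y$ arises from some $\Lambda$.

Let $u$ be a function near $y'$ which is pulled back from $\M_{g_1}$. By Lemma~\ref{lem:plumb}(1) it extends to first order near the right hand side of \eqref{eq:slice}. Pull the extension back along $f'$. By Lemma~\ref{lem:mult}(2) we obtain a section of $\cO_U/I^2\cO_U$, where $I\cO_U$ is formed using $f$.

There is a trace map
\[
 \Tr\colon f_*(\cO_U/I^2\cO_U)\longrightarrow\cO_W/I^2 .
\]
To define it, multiply a section by the pullback of a local volume form on $W$. The Grauert--Riemenschneider theorem gives $R^1f_*\omega_U=0$, so $f_*(\omega_U/I^2\omega_U)=f_*\omega_U/I^2f_*\omega_U$. Now apply the trace $f_*\omega_U\to\omega_W$ and divide by the volume form. Where $f$ is finite, this is the sum over the sheets.

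The trace of our section restricts to $m\cdot(u\circ\alpha)$ on $\Delta$. Hence $u\circ\alpha$ extends to first order near $C$. By Lemma~\ref{lem:plumb}(2) its differential kills $T_xX_1$. Since $u$ was arbitrary, $d\alpha$ maps $T_xX_1$ to the tangent line of the fibre at $y'$. This settles $s=1$.

For $s=2$ use the curve $C=X_1\times\{y_2\}$. By the case $s=1$ and Proposition~\ref{prop:divisor}, $f'$ maps each dominating component of $\Lambda$ to a curve $X_1'\times\{y_2'\}$ in $\Delta^\circ$. No null curve meets $\Delta^\circ$, so $f'(\Lambda)$ is one such curve. The rest of the argument is unchanged.

\subsubsection*{Proof of Proposition~\ref{prop:main}: the branches are trivial}

Take a very general surface $X_1\times X_2\subset\Delta^\circ$. The map $N\to\Mb_g$ is finite and $N$ is normal, so each irreducible component of the preimage of this surface in $N$ dominates it. Such a component is the image of a surface in some $E$. By the first step, $f'$ maps that surface onto some $X_1'\times X_2'\subset\Delta^\circ$.

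No null curve meets $\U^\circ$. Hence $f'$ factors through $N$ near the preimage of $X_1\times X_2$, and we now work on $N$, where $f$ is finite. By Lemma~\ref{lem:mult}(2) the quotient of local equations
\[
 \zeta=f'^*t/f^*t
\]
is regular there. It defines a morphism $f'^*(I/I^2)\to f^*(I/I^2)$.

Let $x\in X_1$ be very general, and let $\Lambda\subset N$ be a connected component of the preimage of $\{x\}\times X_2$. As before it determines a degree $m$ and a branch $\alpha$, and $f'(\Lambda)=\{x'\}\times X_2'$. Let $u$ be \emph{any} holomorphic function near $(X_1',x')$ on $\M_{g_1,1}$. Pullback and trace commute with the connecting homomorphism which defines $\ob$. Therefore
\begin{equation}\label{eq:key}
 m\cdot\ob(u\circ\alpha)=\Tr\bigl(\zeta\cdot f'^*\ob(u)\bigr).
\end{equation}

Fix Hermitian metrics on the four curves. By Lemma~\ref{lem:plumb}(2), the class $\ob(u)$ is represented by $du|_{T_{x'}X_1'}\otimes\nu$, for a fixed smooth $(0,1)$-form $\nu$ on $X_2'$ with values in $K_{X'_2}$. The right hand side of \eqref{eq:key} is a sum of integrals of $\zeta\cdot du\otimes f_2'^*\nu$ over the normalised components of $\Lambda$, with multiplicities at most $\deg f$. Each integral is bounded by a constant times
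\[
 \bigl|du|_{T_{x'}X'_1}\bigr|\cdot\sup|\zeta|\cdot\int\bigl(|df_2|^2+|df_2'|^2\bigr).
\]
The supremum is taken over the compact preimage of $X_1\times X_2$. The last integral is controlled by the degrees of $f_2$ and $f_2'$ on the component, and these are bounded as $x$ varies. The left hand side of \eqref{eq:key} is $mc\,d(u\circ\alpha)|_{T_xX_1}$. We conclude that the derivative of $\alpha|_{X_1}$ is bounded independently of $x$. Exchanging $f$ and $f'$ gives the same for its inverse.

Let $T$ be the normalisation of the algebraic curve in $X_1\times X_1'$ which contains the graph of $\alpha|_{X_1}$. The two bounds say that $T\to X_1$ and $T\to X_1'$ have the same ramification index at every point.

We show that this index is $1$. Let $k'$ be the residue field of $v|_{K'}$. The extension $k'\subset\C(\Delta)$ is finite, so some $F\in k'$ is non-constant on a general curve $X_1\times\{x_2\}$. On $E$ we have $F\circ f=F\circ f'$. So there are non-constant rational functions on $X_1$ and on $X_1'$ with the same pullback to $T$. At the two images of a point of $T$ they have the same local degree $n$. In suitable coordinates the corresponding branch of the curve satisfies $z^n=z'^n$. It is therefore unramified over both sides.

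Thus $T$ is a common finite \'etale cover of $X_1$ and $X_1'$. The Fuchsian group of a very general curve of genus at least $3$ is its own commensurator. Indeed, it is not arithmetic, so its commensurator is discrete \cite{Ma}, and it is a maximal Fuchsian group \cite{Sin}. The Fuchsian group of $X_1'$ is then contained in that of $X_1$. The genera are equal, so the groups are equal. Hence $T$ is the graph of an isomorphism $X_1\to X_1'$, and $\alpha$ is the identity of $\M_{g_1,1}$.

The same argument applies to the other side. So $f$ and $f'$ agree on every $E$, as maps to the coarse space.

\subsubsection*{Proof of Proposition~\ref{prop:main}: there is no ramification}

All $\sigma\in\cS$ now induce the same embedding of the residue field of $v$. Together with Lemma~\ref{lem:mult}(1) this shows that $K/K'$ is totally ramified at $v$, with index $e=|\cS|$. A uniformiser $t$ satisfies an Eisenstein equation over $K'$. So the restrictions of the quotients $\sigma(t)/t$ to $E$ run through all $e$-th roots of unity.

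Return to \eqref{eq:key}. Since $f=f'$ on $\Lambda$, the morphism $\zeta$ is a regular function on this compact connected curve. It is thus constant, and \eqref{eq:key} reads
\[
 m\cdot\ob(u)=m\,\zeta\cdot\ob(u).
\]
Some $u$ has $\ob(u)\ne0$, so $\zeta=1$. Hence $\sigma(t)/t$ restricts to $1$ on $E$ for every $\sigma$, and $e=1$. \qed

\subsection{The rigidity theorem}

\begin{theorem}\label{thm:rigid}
Let $g\ge g_0$, and let $\V$ be a variation on $\Mb_g(r)$ which satisfies \eqref{eq:P}.
\begin{enumerate}
\item Let $U\subset\T_g$ be open and connected, and let $\alpha\colon U\to\T_g$ be holomorphic. If there is a flat graded isomorphism $\V|_U\cong\alpha^*\V$, then $\alpha$ is the restriction of a mapping class.
\item Let $B$ be a connected smooth variety, and let $f,f'\colon B\to\M_g$ be morphisms with $f$ dominant. If $f^*\V\cong f'^*\V$ as local systems, then $f$ and $f'$ agree as maps to the coarse space.
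\end{enumerate}
\end{theorem}

\begin{proof}
(1) The isomorphism intertwines the fields $\theta$ and $\bar\theta$. Since $\theta$ is generically injective, we may shrink $U$ so that $\alpha$ is an open embedding. The Lie algebra $\fg$ is generated locally, so we get a flat graded isomorphism $\fg|_U\cong\alpha^*\fg$. By Proposition~\ref{prop:jets}, the Zariski closure of the image of the graph of $\alpha$ in $\M_g\times\M_g$ has dimension $3g-3$. It therefore defines an embedding $\sigma\colon K\to\bar K$.

The filtered isomorphism $f^*\fg\cong f_\sigma^*\fg$ continues analytically to the universal cover of a corresponding variety $Z$. Two such isomorphisms differ by an automorphism of $\fg_0$ which preserves the Hodge filtration at every point. These automorphisms form an algebraic group whose Lie algebra is stable under monodromy and contained in $F^0$. This Lie algebra is zero, since every factor has a non-zero part of degree $-1$. So the isomorphism is defined on a finite cover of $Z$, and $\sigma$ is admissible.

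By Proposition~\ref{prop:main}, $\alpha$ induces the identity of $\M_g$. It thus agrees with a mapping class on an open set, and hence on all of $U$.

(2) Replace $B$ by a smooth projective variety to which both morphisms extend, with values in $\Mb_g(r)$. By Lemma~\ref{lem:lie}(1) and (2), the two Lie algebras $\fg_B$ are isomorphic, compatibly with the Higgs fields. These have generic rank $3g-3$. So $f'$ is dominant and $\ker df=\ker df'$ at a general point. The image of $(f,f')$ thus has dimension $3g-3$. Restrict to a general complete intersection of this dimension in $B$. It defines an admissible embedding, so the image is the diagonal.
\end{proof}

\section{Modular functors}\label{sec:mf}

In this final section we recall the Hodge structures on conformal blocks. We then check that \eqref{eq:P} holds for every modular functor which is not bounded, and prove the two main theorems.

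\subsection{Hodge structures on conformal blocks}

Let $\calc$ be a modular fusion category. We write $V_g(a_1,\dots,a_n)$ for its conformal blocks with simple labels $a_i$. Let $L=\bigoplus_aa\otimes a^*$ be the canonical coend, the sum running over the simple objects. Then $V_g(a_1,\dots,a_n)$ is non-zero exactly when $L^{\otimes g}$ and $a_1\otimes\dots\otimes a_n$ have a common summand.

\begin{theorem}[\cite{Go1,Go2}]\label{thm:godfard}
The conformal blocks of $\calc$ are flat bundles on finite gerbes over moduli stacks of $r$-twisted curves, for some $r$, and can be defined over a number field. They carry polarisable complex variations of Hodge structure for which the gluing, vacuum and permutation isomorphisms are graded. This structure is unique up to shifting $V_g(a_1,\dots,a_n)$ by $\sum_is(a_i)$, for a function $s$ on simple objects.
\end{theorem}

Degrees may be rational here, which does not affect the Higgs fields. The gerbe acts on $V_g$ by scalars. So $\End V_g$ is a variation on $\Mb_g(r)$.

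\begin{proposition}\label{prop:P}
If the modular functor of $\calc$ is not bounded, then $\End V_g$ satisfies \eqref{eq:P} for all $g\ge6$.
\end{proposition}

\begin{proof}
We first show that some block $V_0(l,b,c,d)$, with $l$ a summand of $L$, has unbounded monodromy. Suppose not.

The Hodge gradings on the multiplicity spaces of $a\otimes b$ define a natural endomorphism $p_{a,b}$ of $a\otimes b$. Its Davydov--Yetter coboundary is
\[
 x_{a,b,c}=\id_a\otimes p_{b,c}+p_{a,b\otimes c}-p_{a\otimes b,c}-p_{a,b}\otimes\id_c .
\]
The associator is parallel transport between two boundary points of the moduli space of four-pointed spheres. On a multiplicity space of $a\otimes b\otimes c$, the map $x_{a,b,c}$ is therefore the difference of the grading operators at these two points. It has trace zero there, and it vanishes if that block has bounded monodromy.

Let $a,b,c$ be simple and put $l=a\otimes a^*$. By our supposition $x_{l,-,-}=0$. The cocycle identity for $(l,a,b,c)$ then reads
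\[
 x_{l\otimes a,b,c}=\id_l\otimes x_{a,b,c}.
\]
Close the last two strands of $a\otimes a^*\otimes a$ with a coevaluation and an evaluation, and use naturality in the first argument. This gives
\[
 \dim(a)\,x_{a,b,c}=\id_a\otimes\mathrm{ptr}_a(x_{a,b,c}),
\]
where $\mathrm{ptr}_a$ is the left partial trace. As $\dim(a)\ne0$, the map $x_{a,b,c}$ acts trivially on the first tensor factor. By the mirror argument it acts trivially on the third. So it is a scalar, and the scalar is zero because of the trace condition.

Thus $p$ is a $2$-cocycle. By Ocneanu rigidity \cite[Thm.~2.27]{ENO} it is a coboundary. After a shift as in Theorem~\ref{thm:godfard}, all two- and three-point blocks on the sphere are then concentrated in degree $0$. By gluing, so is every block. All Higgs fields vanish, so the modular functor is bounded. This is a contradiction.

Now let $V_0(l,b,c,d)$ be unbounded, with $l$ a summand of $L$, and let $1\le i\le g/2$. Cut the surface of genus $g$ into a surface of genus $i$ with one boundary circle, a four-holed sphere, and a surface of genus $g-i-2\ge1$ with three boundary circles. Both $l$ and $l^*$ occur in every positive tensor power of $L$. Hence $V_i(l^*)$ and $V_{g-i-2}(b^*,c^*,d^*)$ are non-zero. By gluing, $V_0(l,b,c,d)$ occurs in the restriction of $V_g$ to the four-holed sphere.

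The mapping class group of that sphere is generated by its boundary twists and by the pushes of the circle labelled $l$. The former act on this block by roots of unity, and the latter lie in $\Pi_i$. All determinants have modulus one, since the group is generated by Dehn twists. So $\Pi_i$ is unbounded on $\End V_g$.
\end{proof}

\subsection{The Torelli theorems}

\begin{theorem}\label{thm:torelli}
Let $\calc$ be a modular fusion category whose modular functor is not bounded, and let $g\ge g_0$. For all $X$ outside a subset of $\M_g$ of measure zero, every curve $Y$ of genus $g$ for which $H_\calc(Y)$ is isogenous to $H_\calc(X)$ is isomorphic to $X$.
\end{theorem}

\begin{proof}
Trivialise $V_g$ over $\T_g$ by flat sections. For each of the countably many automorphisms $h$ of the $\Qb$-form of $V_g$, let
\[
 Z_h=\{(X,Y)\in\T_g\times\T_g\mid hV^p_X=V^p_Y\text{ for all }p\}.
\]
The condition says that $h$ respects the Hodge filtration, which is holomorphic, and the opposite filtration, which is anti-holomorphic. So $Z_h$ is a complex analytic set. Write it as a countable union of connected complex submanifolds $S$.

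If the first projection is nowhere submersive on $S$, its image has measure zero. We discard all these images and their translates under $\Mod_g$.

Otherwise the Higgs field has generic rank $3g-3$ on $S$, by \eqref{eq:rank}. It can be computed from either projection. So near a general point both projections are submersions with the same fibres, and $S$ is the graph of a local biholomorphism $\alpha$. Conjugation by $h$ is a flat graded isomorphism $\End V_g\cong\alpha^*\End V_g$. By Proposition~\ref{prop:P} and Theorem~\ref{thm:rigid}(1), $\alpha$ is a mapping class. By the identity theorem all of $S$ lies in its graph.
\end{proof}

\begin{theorem}\label{thm:families}
Let $\calc$ be a modular fusion category with a Galois conjugate whose modular functor is not bounded. Let $X\to B$ and $Y\to B$ be families of smooth curves of genus $g\ge g_0$ over a connected smooth variety, the first of which dominates $\M_g$. If their monodromy representations $\pi_1(B)\to\mathrm{PGL}(V_g)$ are conjugate, then $X_b\cong Y_b$ for all $b\in B$.
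\end{theorem}

\begin{proof}
Conjugacy of representations is preserved by field automorphisms of $\C$. So we may assume that the modular functor of $\calc$ itself is not bounded. The two pullbacks of $\End V_g$ are isomorphic. Now apply Proposition~\ref{prop:P} and Theorem~\ref{thm:rigid}(2).
\end{proof}

\begin{remark}\label{rem:nonss}
\begin{enumerate}
\item The simplest example is the Yang--Lee category, whose four-point block uniformises a hyperbolic triangle orbifold \cite{DM}. Theorem~\ref{thm:torelli} applies to it, and Theorem~\ref{thm:families} applies also to its unitary Galois conjugate, the Fibonacci category.
\item No irreducibility, Zariski density or integrality of the representations is used. Lemma~\ref{lem:quasi} is what allows the mapping class group to permute the simple factors of the monodromy.
\item For the non-semisimple modular functors of \cite{HR}, Dehn twists can have infinite order, so the blocks need not extend to $\Mb_g(r)$. Neither Theorem~\ref{thm:godfard} nor our proof covers this case.
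\end{enumerate}
\end{remark}

\end{document}
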